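\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ol}{\mathcal{O}_\lambda}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tl}{\widetilde{\lambda}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\dTh}{d_{\mathrm{Th}}}
\DeclareMathOperator{\Sp}{\mathsf{Sp}}

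\begin{document}

\title[Orthogeodesic foliations and Thurston geodesics]{Orthogeodesic foliations for arbitrary laminations\\ and geodesics of the Thurston metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calderon and Farre extended Mirzakhani's conjugacy between the earthquake and horocycle flows to a bijection. We prove that this bijection also matches geodesics: the preimage of every Teichm\"uller geodesic is a unit-speed Thurston geodesic that stretches exactly the horizontal lamination and converges to the vertical foliation. We also extend the homeomorphism underlying the bijection from measured laminations to all geodesic laminations. This confirms two predictions of Calderon and Farre. The main tool is a maximum principle for the circles inscribed in a hyperbolic surface with boundary.
\end{abstract}

\maketitle

\section{Main results}

\subsection{Conjugating Teichm\"uller and Thurston geodesics}
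Let $S$ be a closed oriented surface of genus at least $2$. Its Teichm\"uller space $\T(S)$ carries a flat-geometric metric, due to Teichm\"uller, and a hyperbolic-geometric one, due to Thurston \cite{Thu}. Geodesics of the first are the projections of orbits of $g_t=\operatorname{diag}(e^t,e^{-t})$ acting on quadratic differentials. The second is the asymmetric distance
\[\dTh(X,X')=\log\inf\{\operatorname{Lip}(F)\mid F:X\to X' \text{ respects the markings}\}.\]
When $X\ne X'$, the points of $X$ at which every optimal map has local Lipschitz constant $e^{\dTh(X,X')}$ form a geodesic lamination, the \emph{tension lamination} from $X$ to $X'$.

Mirzakhani connected the flat and hyperbolic pictures by an almost everywhere defined conjugacy between the earthquake and horocycle flows \cite{Mir}. Calderon and Farre extended it to a bijection \cite[Theorem A]{CF1}, as follows. Given $X\in\T(S)$ and a geodesic lamination $\lambda$, the fibers of the closest point projection to $\lambda$ assemble into the \emph{orthogeodesic foliation} $\Ol(X)$, whose transverse measure is arclength along $\lambda$. (This foliation also appears in \cite{CDR}.) When $\lambda$ is a nonzero measured lamination, they set
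\[\cO(X,\lambda)=q(\Ol(X),\lambda),\]
the quadratic differential with vertical foliation $\Ol(X)$ and horizontal foliation $\lambda$. The map $\cO$ is a mapping class group equivariant bijection onto the space of nonzero marked quadratic differentials, and it takes earthquake flow to horocycle flow.

Our first result is that the same bijection exchanges the geodesics of the two metrics, with no exceptions.

\begin{maintheorem}\label{main:conj}
Let $q$ be any nonzero holomorphic quadratic differential on $S$, with vertical foliation $\eta$ and horizontal lamination $\lambda$. Write $\cO^{-1}(g_tq)=(X_t,e^{-t}\lambda)$. Then for all $s<t$,
\[\dTh(X_s,X_t)=t-s,\]
and the tension lamination from $X_s$ to $X_t$ is exactly the support of $\lambda$. Moreover, $X_t$ converges to $[\eta]$ in Thurston's compactification as $t\to\infty$.
\end{maintheorem}

Thus $\cO$ simultaneously conjugates earthquake flow to horocycle flow and a flow along Thurston geodesics to Teichm\"uller geodesic flow.

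The paths $t\mapsto X_t$ are the \emph{dilation rays} of \cite{CF1}. For maximal $\lambda$ they are Thurston's stretch lines. Calderon and Farre proved that they are geodesics when $X_0\setminus\lambda$ consists of regular ideal polygons and ideal quadrilaterals, and predicted that this always holds \cite[Theorem B and \S15.3]{CF1}. Theorem \ref{main:conj} allows any configuration of horizontal saddle connections. For example, it covers every Jenkins--Strebel differential.

Later work on $\cO$ has concerned its continuity and its applications to equidistribution \cite{CF2}; no conjugacy between the two unipotent flows is continuous everywhere \cite{AHW}. In another direction, Pan and Wolf used harmonic maps to construct Thurston geodesics that stretch a given lamination, and a flow along such geodesics that is compatible with earthquakes \cite{PW}. Their geodesics are defined by scaling a Hopf differential and are not known to be dilation rays.

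\subsection{Laminations without measures}
The bijection $\cO$ rests on the fact that, for \emph{measured} $\lambda$, the map $\Ol$ is a homeomorphism onto the set of foliations that bind $S$ together with $\lambda$ \cite[Theorem D]{CF1}. Calderon and Farre expected a similar statement without the measure, and left it open because of spiraling leaves \cite[\S1.3]{CF1}. Spiraling does cause new behavior: their description of the possible shapes of $X\setminus\lambda$ fails in its presence \cite[\S2.2]{CT}.

For a nonempty geodesic lamination $\lambda$, define
\[\MF(\lambda)=\{\eta\in\MF(S)\mid i(\eta,\mu)>0\text{ for every measured lamination $\mu\neq0$ that does not cross }\lambda\}.\]
Here two laminations \emph{cross} if they have a transverse intersection. For measured $\lambda$ this is the binding condition.

\begin{maintheorem}\label{main:homeo}
For every nonempty geodesic lamination $\lambda$, the map $\Ol$ is a homeomorphism from $\T(S)$ onto $\MF(\lambda)$.
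\end{maintheorem}

This contains both the homeomorphism of Calderon and Farre and Thurston's parametrization of $\T(S)$ by horocyclic foliations, which is the case of maximal $\lambda$ \cite[\S9]{Thu}. Since $\MF(\lambda)$ is a cone, it gives dilation rays for every lamination.

\begin{maintheorem}\label{main:rays}
Let $\lambda$ be a nonempty geodesic lamination, let $\eta\in\MF(\lambda)$, and set $X_t=\Ol^{-1}(e^t\eta)$ for $t\in\RR$.
\begin{enumerate}
\item For $s<t$ we have $\dTh(X_s,X_t)=t-s$. This distance is realized by a map that takes each leaf of $\lambda$ to the corresponding leaf and multiplies its arclength by $e^{t-s}$.
\item The tension lamination from $X_s$ to $X_t$ is contained in $\lambda$ and contains every minimal sublamination of $\lambda$.
\item For every closed curve $\gamma$ there is a constant $C=C(\gamma,\lambda,\eta)$ such that for all $t\ge0$,
\[e^t\,i(\gamma,\eta)\le\ell_{X_t}(\gamma)\le e^t\,i(\gamma,\eta)+C.\]
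\end{enumerate}
\end{maintheorem}

For stretch lines, the estimate in (3) is due to Papadopoulos \cite{Pap}.

\subsection{Rescaling the spine}
The geometric content of Theorem \ref{main:rays} lies in the components of $X\setminus\lambda$. Such a component $Y$ is a \emph{crowned surface}. The points of $Y$ with more than one shortest path to $\partial Y$ form a ribbon graph, the \emph{spine} $\Sp(Y)$, and each edge is given the length of its projection to $\partial Y$. This metric ribbon graph determines $Y$ and can be prescribed freely (Theorem \ref{thm:spine}). The \emph{radius} at a point of the spine is its distance to $\partial Y$.

\begin{maintheorem}\label{main:crowned}
Let $Y$ and $Y'$ be crowned surfaces whose spines have the same underlying marked ribbon graph.
\begin{enumerate}
\item If every edge is at least as long in $\Sp(Y')$ as in $\Sp(Y)$, then the radius at every vertex is at most as large in $Y'$ as in $Y$.
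\item If $\Sp(Y')=K\cdot\Sp(Y)$ with $K\ge1$, then there is a $K$-Lipschitz map $Y\to Y'$ respecting the markings that takes boundary to boundary and multiplies boundary arclength by $K$.
\end{enumerate}
\end{maintheorem}

Maps as in (2) are called \emph{boundary-tight} by Calderon and Tao. They proved that the existence of such a map forces $\Sp(Y)=K^{-1}\Sp(Y')+O(1)$, and constructed large families of examples \cite{CT}. Earlier constructions for particular surfaces appear in \cite{Thu,PY,HP}. Theorem \ref{main:crowned} shows that the exact equality is sufficient, for every surface and every $K\ge 1$.

\section{About the proof}

The first theorem is a special case of the third.

\begin{proof}[Proof of Theorem \ref{main:conj}, given Theorem \ref{main:rays}]
We have $g_t\,q(\eta,\lambda)=q(e^t\eta,e^{-t}\lambda)$, and $\Ol$ depends only on the support of $\lambda$. Hence $X_t=\Ol^{-1}(e^t\eta)$, and (1) gives the distance. The support of a measured lamination is the union of its minimal sublaminations, so (2) identifies the tension lamination. By (3), $e^{-t}\ell_{X_t}(\gamma)\to i(\gamma,\eta)$ for every $\gamma$, which is convergence to $[\eta]$.
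\end{proof}

\subsection{A discontinuous stretch}
Cut a crowned surface along its spine. Each piece is a collar of a boundary geodesic, with Fermi coordinates $(x,y)$ and metric $\cosh^2y\,dx^2+dy^2$. The map $(x,y)\mapsto(e^tx,y)$ is $e^t$-Lipschitz on each collar, but these maps disagree along the spine.

We make no attempt to repair the disagreement. If the collars of the target are thinner than those of the source, then the images of adjacent collars overlap. To first order in $t$, an overlap can only shorten a geodesic that crosses it. This bounds the distances between boundary points, and the equivariant Kirszbraun--Valentine theorem of Gu\'eritaud and Kassel \cite{GK} then supplies a continuous map. Discontinuous vector fields with a one-sided Lipschitz bound are used in a related way in \cite{DGK}.

\subsection{A maximum principle}
It remains to show that the collars do become thinner. The radii at the vertices of the spine solve a finite system of equations, which says that the total angle at each vertex is $2\pi$. This resembles a circle packing, and Theorem \ref{main:crowned}(1) resembles the discrete Schwarz lemma of \cite{BeS}. The usual comparison of angles fails here, however, because some of the angles are obtuse. We restore it by changing the quantity being summed at those vertices where the radius does not increase.

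\section{Outline of the paper}

\para{\S\ref{sec:prelim}: Preliminaries}
We recall spines and dual trees, and record a lemma that passes estimates from the complement of a lamination to the whole surface.

\para{\S\S\ref{sec:radii}--\ref{sec:stretch}: Crowned surfaces}
These sections prove the two parts of Theorem \ref{main:crowned}.

\para{\S\S\ref{sec:glue}--\ref{sec:rays}: Closed surfaces}
Section \ref{sec:glue} computes the distance between two surfaces with proportional orthogeodesic foliations. In particular $\Ol$ is injective, and Section \ref{sec:homeo} completes the proof of Theorem \ref{main:homeo}. Theorem \ref{main:rays} is proved in Section \ref{sec:rays}. Shear-shape cocycles are not needed.

\section{Spines and dual trees}\label{sec:prelim}

Throughout, $d$ denotes hyperbolic distance in $\HH^2$.

\subsection{Crowned surfaces}
A \emph{crowned surface} $Y$ is a connected, complete, finite-area hyperbolic surface with nonempty geodesic boundary and no cusps. Its noncompact boundary geodesics are asymptotic in pairs along \emph{spikes}. Ideal polygons and compact surfaces with boundary are included. We view the universal cover $\tY$ as a convex subset of $\HH^2$ and write $\rho$ for the distance to $\partial\tY$.

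The \emph{cell} $C_g$ of a boundary geodesic $g$ is the set of points of $\tY$ at which $d(\cdot,g)=\rho$. The cells are convex, because bisectors of disjoint geodesics are geodesics, and they form a locally finite cover of $\tY$. The points lying in two or more cells form a tree, whose quotient is $\Sp(Y)$. This is a finite graph with geodesic edges and vertices of valence at least $3$. One infinite edge, or \emph{ray}, runs out each spike.

Following the perpendiculars to the boundary retracts $Y$ onto its spine. By the definition of the edge lengths, this takes each boundary geodesic of $\tY$ isometrically to a line in the lifted spine.

\begin{theorem}[{Luo \cite{Luo}; Calderon--Farre \cite[Theorem 6.4]{CF1}}]\label{thm:spine}
For each topological type $\Sigma$ of crowned surface, $\Sp$ is a homeomorphism from $\T(\Sigma)$ to the space of marked metric ribbon graphs of type $\Sigma$ with all valences at least $3$ (equivalently, of weighted filling arc systems on $\Sigma$).
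\end{theorem}

We write $Y_t$ for the surface with spine $e^t\Sp(Y)$. Scaling identifies the two spines, and hence the two boundaries. We write $z_t$ for the point of $\tY_t$ corresponding to a point $z$ on the spine or boundary of $\tY$.

We also use the following results on Lipschitz maps.

\begin{theorem}[{Gu\'eritaud--Kassel \cite[Theorems 1.6 and 1.3]{GK}}]\label{thm:GK}\
\begin{enumerate}
\item Let $j,j'$ be discrete faithful representations of a finitely generated group in $\mathsf{PSL}_2\RR$. Every $(j,j')$-equivariant map from a nonempty invariant subset of $\HH^2$ to $\HH^2$ with Lipschitz constant $K\ge1$ has an equivariant $K$-Lipschitz extension to $\HH^2$.
\item Let $X\neq X'$ in $\T(S)$ and $K=e^{\dTh(X,X')}$. The tension lamination is a geodesic lamination, and the lift of every optimal map multiplies all distances along each of its lifted leaves by $K$.
\end{enumerate}
\end{theorem}

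\subsection{The leaf space}
Let $\lambda$ be a nonempty geodesic lamination on $X\in\T(S)$, with lift $\tl\subset\tX=\HH^2$. The completion of $X\setminus\lambda$ is a finite union of crowned surfaces, each foliated by the fibers of the retraction onto its spine. In a spike, these fibers are isotopic rel boundary to horocyclic arcs. The foliations extend across $\lambda$ to the measured foliation $\Ol(X)$; this does not require a measure on $\lambda$ \cite[\S5.2]{CF1}.

Let $d_X(a,b)$ be the infimal transverse measure of a path from $a$ to $b$ in $\tX$, and let $D_X:\tX\to T_X$ be the metric quotient of this pseudometric. Call a segment of a leaf of $\tl$ \emph{horizontal}, and an embedded path in a (possibly singular) leaf of the lifted foliation \emph{vertical}. We use three standard properties.
\begin{enumerate}
\item[(T1)] $T_X$ is an $\RR$-tree which, with its $\pi_1(S)$ action, depends only on the measure class of $\Ol(X)$. The translation length of $\gamma$ is $i(\gamma,\Ol(X))$.
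\item[(T2)] $D_X$ is $1$-Lipschitz and is isometric on every leaf of $\tl$. On a complementary component $\tY$, it is the retraction onto the spine followed by an isometric embedding of the spine.
\item[(T3)] Any $p,q\in\tl$ are joined by a finite concatenation of horizontal and vertical paths, with corners on $\tl$, whose horizontal length is $d_X(p,q)$.
\end{enumerate}
Indeed, any two points are joined by a quasi-transverse path, and such paths minimize transverse measure \cite[Expos\'e 5]{FLP}. Leaves of $\tl$ and reduced paths in a spine are quasi-transverse, and closest point projection does not increase length, which gives (T2). For (T3), every leaf of the foliation meets $\tl$. So by compactness a transverse arc can be cut into finitely many pieces that slide along the foliation into $\tl$.

Suppose that $d'\le d$ is any pseudometric on $\HH^2$ that agrees with $d$ on each leaf of $\tl$, such as $d_X$. If $q$ lies on the leaf $g$, then for every point $p$,
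\begin{equation}\label{eq:basic}
d(p,q)\le 2\,d(p,g)+d'(p,q).
\end{equation}
To see this, let $q'$ be the point of $g$ closest to $p$ and note that $d(q',q)=d'(q',q)\le d(q',p)+d'(p,q)$.

\subsection{Summing over gaps}
Fix a Riemannian metric on the space of geodesics of $\HH^2$. Given distinct leaves $g_0,g_1$ of $\tl$, let $\Lambda$ be the compact, linearly ordered set consisting of $g_0$, $g_1$, and the leaves separating them. A \emph{gap} is a pair $(g,g')$ of consecutive elements of $\Lambda$. The two leaves of a gap bound a common complementary component.

\begin{lemma}\label{lem:gaps}
If $F$ is a H\"older map from $\Lambda$ to a metric space $M$, then
\[d_M(F(g_0),F(g_1))\le\sum_{\text{gaps }(g,g')}d_M(F(g),F(g')).\]
\end{lemma}
\begin{proof}
By Birman and Series \cite{BS}, the set of leaves of $\tl$ has Hausdorff dimension zero in the space of geodesics. The function $\psi(g)=d_M(F(g_0),F(g))$ is H\"older, so $\psi(\Lambda)$ has Lebesgue measure zero. Identify $\Lambda$ with a closed subset of a geodesic segment from $g_0$ to $g_1$, and extend $\psi$ affinely over the complementary intervals. The extension is continuous, so the images of these intervals cover almost all of $[0,\psi(g_1)]$. The image of the interval for $(g,g')$ has length at most $d_M(F(g),F(g'))$.
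\end{proof}

A \emph{section} is a map $\sigma:\Lambda\to\HH^2$ with $\sigma(g)\in g$ for all $g$. Two kinds of sections are Lipschitz.
\begin{itemize}
\item Intersection with a geodesic segment from $g_0$ to $g_1$ is Lipschitz by transversality.
\item A section whose image has $d'$-diameter zero, with $d'$ as in \eqref{eq:basic}, satisfies $d(\sigma(g),\sigma(g'))\le2\,d(\sigma(g),g')$. It is therefore bounded, and then Lipschitz.
\end{itemize}
Intersection with a vertical path is a section of the second kind.

\section{A maximum principle for inscribed circles}\label{sec:radii}

\subsection{The angle equations}
Cut a crowned surface $Y$ along its spine and along the shortest paths from the vertices of the spine to $\partial Y$. A compact edge of length $c$, whose endpoints have radii $r_0$ and $r_1$, gives two mirror copies of a quadrilateral. This quadrilateral has a base of length $c$ and two legs of lengths $r_0,r_1$ perpendicular to the base. Let $w$ be the length of its top side and let $\theta_0,\theta_1\in(0,\pi)$ be its top angles. These are analytic functions of $(c,r_0,r_1)\in\RR_{>0}^3$, and
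\begin{equation}\label{eq:GB}
\theta_0+\theta_1<\pi
\end{equation}
by Gauss--Bonnet. One of the two angles may be obtuse.

In Fermi coordinates over the base, the top side is the graph
\begin{equation}\label{eq:top}
\tanh y=\frac{\sinh(c-x)}{\sinh c}\tanh r_0+\frac{\sinh x}{\sinh c}\tanh r_1 .
\end{equation}
Its slope at $x=0$ gives
\begin{equation}\label{eq:cot}
\cot\theta_0=\frac{\sinh r_0\cosh c-\cosh r_0\tanh r_1}{\sinh c}.
\end{equation}
We also have the standard identities
\[\cosh w=\cosh r_0\cosh r_1\cosh c-\sinh r_0\sinh r_1,\qquad \sinh w\sin\theta_0=\cosh r_1\sinh c,\]
and the same formulas with the indices exchanged. In particular,
\begin{equation}\label{eq:L}
L:=\cosh r_0\sin\theta_0=\cosh r_1\sin\theta_1 .
\end{equation}

A ray whose vertex has radius $r$ gives two copies of a right triangle with one ideal vertex. Its angle $\theta$ at the vertex of the spine is acute, and $L:=\cosh r\sin\theta=1$. We regard a ray as having one half-edge and a compact edge as having two. Each half-edge $h$ then carries an angle $\theta_h$, and since $Y$ has no cone points,
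\begin{equation}\label{eq:angle}
\sum_{h\text{ at }v}\theta_h=\pi\qquad\text{for every vertex }v.
\end{equation}

\para{Variations}
Dots denote first-order variations. Differentiating \eqref{eq:cot} and simplifying with the identities above gives
\begin{equation}\label{eq:var}
\sinh w\;\dot\theta_0=-\cosh w\sin\theta_0\;\dot r_0+\sin\theta_1\;\dot r_1-\cosh r_1\cos\theta_1\;\dot c .
\end{equation}
Adding the symmetric formula, we obtain
\begin{equation}\label{eq:sum}
\sinh w\,(\dot\theta_0+\dot\theta_1)=-(\cosh w-1)(\sin\theta_0\;\dot r_0+\sin\theta_1\;\dot r_1)-L(\cot\theta_0+\cot\theta_1)\,\dot c .
\end{equation}
By \eqref{eq:GB} we have $\cot\theta_0+\cot\theta_1>0$. So the coefficients of $\dot r_0$, $\dot r_1$, and $\dot c$ in \eqref{eq:sum} are all negative.

Finally, set $\beta=\dot L/L$. This number depends only on the edge and vanishes for rays. At each half-edge,
\begin{equation}\label{eq:beta}
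\beta=\tanh r\;\dot r+\cot\theta\;\dot\theta .
\end{equation}

\subsection{Monotonicity of the radii}

\begin{proposition}\label{prop:max}
Suppose that variations $(\dot c_e)$ of the edge lengths and $(\dot r_v)$ of the radii satisfy the linearization of \eqref{eq:angle}. If $\dot c_e\ge0$ for every compact edge, then $\dot r_v\le0$ for every vertex.
\end{proposition}

For a half-edge $h$ at the vertex $v$, belonging to the edge $e$, define
\[J_h=\begin{cases}
\dot\theta_h&\text{if }\dot r_v>0,\\
\beta_e\tan\theta_h&\text{if }\dot r_v\le0\text{ and }\beta_e>0,\\
0&\text{if }\dot r_v\le0\text{ and }\beta_e\le0.
\end{cases}\]
In the second case, \eqref{eq:beta} shows that $\theta_h\ne\pi/2$. We will add up the $J_h$ first by vertices and then by edges.

\begin{lemma}\label{lem:vertex}
The sum of the $J_h$ at any vertex is nonnegative.
\end{lemma}
\begin{proof}
If $\dot r>0$, the sum is $\sum\dot\theta_h=0$. Suppose that $\dot r\le0$. A term can then be negative only if its angle is obtuse and its $\beta$ is positive. If there is such a term, give it index $0$. By \eqref{eq:angle}, the other angles $\theta_1,\dots,\theta_n$ have sum $\pi-\theta_0<\pi/2$. Hence $J_i\ge\beta_i\tan\theta_i$ for every $i$, and \eqref{eq:beta} gives
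\[\sum_{i=0}^nJ_i\ge\sum_{i=0}^n\big(\dot\theta_i+\dot r\tanh r\tan\theta_i\big)
=\dot r\tanh r\,\Big(\sum_{i=1}^n\tan\theta_i-\tan\sum_{i=1}^n\theta_i\Big).\]
The right-hand side is nonnegative, because $\dot r\le0$ and $\tan$ is superadditive on $[0,\pi/2)$.
\end{proof}

\begin{lemma}\label{lem:edge}
The sum of the $J_h$ on any edge is nonpositive. It is negative if $\dot r>0$ at some endpoint of the edge.
\end{lemma}
\begin{proof}
On a ray, $\beta=0$ and $\theta$ is acute. Thus $J=0$ if $\dot r\le0$, and $J=\dot\theta<0$ by \eqref{eq:beta} if $\dot r>0$.

Consider a compact edge. If $\dot r_0$ and $\dot r_1$ are both positive, the claim follows from \eqref{eq:sum}. Otherwise there are three cases.

\emph{Case 1: $\beta\le0$.} If neither $\dot r_i$ is positive, then $J_0=J_1=0$. So assume $\dot r_1\le0<\dot r_0$, in which case $J_0+J_1=\dot\theta_0$. If $\theta_0$ is acute, then $\dot\theta_0<0$ by \eqref{eq:beta}. If not, then $\theta_1$ is acute by \eqref{eq:GB}, and $\dot\theta_0<0$ by \eqref{eq:var}.

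\emph{Case 2: $\beta>0$, and some end with $\dot r_i\le0$ is obtuse.} Say that $i=1$. Then $\theta_0<\pi-\theta_1<\pi/2$. We have $J_0\le\beta\tan\theta_0$, by definition if $\dot r_0\le0$ and by \eqref{eq:beta} if $\dot r_0>0$. Therefore
\[J_0+J_1\le\beta(\tan\theta_0+\tan\theta_1)<0 .\]

\emph{Case 3: $\beta>0$, and every end with $\dot r_i\le0$ is acute.} Consider the variation of the quadrilateral given by
\[(\dot c,\dot r_0,\dot r_1)=(1,\,0,\,\cosh r_1\cot\theta_1),\]
which prolongs the top side beyond its endpoint $1$. It fixes $\theta_0$ by \eqref{eq:var}, and so it fixes $L$. If $\dot r_1\le0$, then adding a nonnegative multiple of it to our variation makes $\dot r_1=0$. This keeps $\dot c\ge0$ and does not change $\beta$, $\dot r_0$, or $\dot\theta_0$. By \eqref{eq:beta}, the new value of $\dot\theta_1$ is $\beta\tan\theta_1=J_1$.

Do the same at the other end if $\dot r_0\le0$. In the resulting variation, the base does not shrink, the legs vary by $\max(\dot r_i,0)$, and the angles vary by $J_i$. The claim follows from \eqref{eq:sum}.
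\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:max}]
The sum of all the $J_h$ is nonnegative by Lemma \ref{lem:vertex}. If some $\dot r_v$ were positive, it would be negative by Lemma \ref{lem:edge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:crowned}(1)]
Fix the marked ribbon graph. By Theorem \ref{thm:spine}, the surface depends continuously on the edge lengths. So do the radii, since each vertex is a transverse intersection of two bisectors of boundary geodesics.

Applying Proposition \ref{prop:max} to $\pm\dot r$ with $\dot c=0$ shows that the differential of the square system \eqref{eq:angle} with respect to the radii is invertible. By the implicit function theorem, the radii are analytic functions of the edge lengths. By Proposition \ref{prop:max} again, all of their partial derivatives are nonpositive.
\end{proof}

\begin{corollary}\label{cor:rho}
For every point $z$ of $\Sp(Y)$, the radius $\rho(z_t)$ in $Y_t$ is an analytic, nonincreasing function of $t$.
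\end{corollary}
\begin{proof}
We have just proved this for vertices. On a compact edge, use \eqref{eq:top} with $c$ and $x$ multiplied by $e^t$. For $0\le a\le c$, the ratio $\sinh(e^ta)/\sinh(e^tc)$ is nonincreasing in $t$, since $u\coth u$ is increasing for $u>0$. On a ray from the vertex $v$, the point at distance $x$ satisfies $\tanh\rho(z_t)=\exp(-e^tx)\tanh\rho(v_t)$.
\end{proof}

\section{Stretching a crowned surface}\label{sec:stretch}

For a geodesic $k$ in $\tY$ with arclength parameter $\tau$, set
\[\cE(k)=\int_k\Big(\frac{d\rho}{d\tau}\Big)^2d\tau .\]

\begin{proposition}\label{prop:boundary}
For all $p,q\in\partial\tY$ and $t\ge0$,
\[e^{-t}\,d(p_t,q_t)\le d(p,q)-\int_0^te^{-s}\,\cE([p_s,q_s])\,ds .\]
\end{proposition}
\begin{proof}
The polygons of Section \ref{sec:radii} depend analytically on $t$. We may therefore place the $\tY_t$ in $\HH^2$ so that each boundary geodesic, with its parametrization, moves analytically. Assume $p\ne q$. It suffices to prove that
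\begin{equation}\label{eq:diff}
\frac{d}{dt}\,d(p_t,q_t)\le d(p_t,q_t)-\cE([p_t,q_t]).
\end{equation}
Since $(Y_s)_t=Y_{s+t}$, it is enough to do so at $t=0$.

\para{A vector field on each cell}
Parametrize a boundary geodesic $g$ of $\tY$ by arclength $x$. Let $\Phi_{g,t}(x,y)$ be the point at signed distance $y$ along the inward perpendicular to $\partial\tY_t$ at $g(x)_t$. This is a diffeomorphism $\RR^2\to\HH^2$, and it pulls the hyperbolic metric back to $e^{2t}\cosh^2y\,dx^2+dy^2$. Define
\[V_g=\big(\partial_t|_{t=0}\Phi_{g,t}\big)\circ\Phi_{g,0}^{-1},\]
and let $n_g=\partial_y$ be the gradient of the signed distance to $g$. Differentiating the metric in $t$ shows that for every unit vector $\xi$,
\begin{equation}\label{eq:strain}
\langle\nabla_\xi V_g,\xi\rangle=\cosh^2y\;dx(\xi)^2=1-\langle n_g,\xi\rangle^2 .
\end{equation}

Now let $z\in C_g\cap C_{g'}$ with $g\neq g'$. Then $z_t=\Phi_{g,t}(x,\rho(z_t))=\Phi_{g',t}(x',\rho(z_t))$ for some $x$ and $x'$ independent of $t$. Writing $\dot\rho(z)$ for the derivative of $\rho(z_t)$ at $0$, we obtain
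\begin{equation}\label{eq:jump}
V_{g'}(z)-V_g(z)=\dot\rho(z)\,(n_g-n_{g'}).
\end{equation}

\para{First variation}
Let $\xi$ be the unit tangent vector of $[p,q]$. Since the cells are convex and locally finite, we can subdivide $[p,q]$ at points $p=z_0,z_1,\dots,z_{m+1}=q$ so that $[z_i,z_{i+1}]\subset C_{g_i}$ and $g_{i-1}\ne g_i$. The velocities of $p_t$ and $q_t$ are $V_{g_0}(p)$ and $V_{g_m}(q)$. By \eqref{eq:strain} and \eqref{eq:jump},
\begin{align*}
\frac{d}{dt}\Big|_{t=0}d(p_t,q_t)&=\langle V_{g_m}(q),\xi\rangle-\langle V_{g_0}(p),\xi\rangle\\
&=d(p,q)-\cE([p,q])+\sum_{i=1}^m\dot\rho(z_i)\,\langle n_{g_{i-1}}-n_{g_i},\xi\rangle .
\end{align*}
Along $[p,q]$, the function $d(\cdot,g_{i-1})-d(\cdot,g_i)$ is nonpositive just before $z_i$ and vanishes at $z_i$. Its derivative $\langle n_{g_{i-1}}-n_{g_i},\xi\rangle$ at $z_i$ is therefore nonnegative. By Corollary \ref{cor:rho}, $\dot\rho(z_i)\le0$. So the last sum is nonpositive, which proves \eqref{eq:diff}.
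\end{proof}

\begin{proof}[Proof of Theorem \ref{main:crowned}(2)]
Write $K=e^t$. The equivariant map $p\mapsto p_t$ multiplies boundary arclength by $K$, and it is $K$-Lipschitz by Proposition \ref{prop:boundary}. Extend it by Theorem \ref{thm:GK}(1), and compose with the closest point projection onto the convex set $\tY_t$.
\end{proof}

\section{Gluing along the lamination}\label{sec:glue}

From now on $\lambda$ is an arbitrary nonempty geodesic lamination on $S$. The next proposition plays the role of \cite[Lemma 11]{Bon} in the theory of shear coordinates. Maps to trees are also used to control optimal maps in \cite{PW,CT}.

\begin{proposition}\label{prop:glue}
Suppose that $\Ol(X)=\eta$ and $\Ol(X')=e^t\eta$ with $t\ge0$. Then there is an equivariant $e^t$-Lipschitz map $f:\tl\to\tX'$ that takes each leaf to the corresponding leaf and multiplies its arclength by $e^t$. On the boundary of each complementary component, $f$ is the map $p\mapsto p_t$. Moreover:
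\begin{enumerate}
\item $\dTh(X,X')=t$, and $f$ extends to the lift of an optimal map.
\item For every closed curve $\gamma$ we have $e^ti(\gamma,\eta)\le\ell_{X'}(\gamma)\le e^ti(\gamma,\eta)+C$, where $C$ depends only on $X$, $\lambda$, and $\gamma$.
\end{enumerate}
\end{proposition}
\begin{proof}
By (T1), there is an equivariant bijection $h:T_X\to T_{X'}$ that multiplies distances by $e^t$. Let $\varphi:\tX\to\tX'$ be the lift of a diffeomorphism respecting the markings. For a leaf $g$ of $\tl$, let $g^*$ be the corresponding leaf in $\tX'$. It is at bounded Hausdorff distance from $\varphi(g)$.

By cocompactness, $hD_X$ and $D_{X'}\varphi$ are a bounded distance apart. Hence the lines $hD_X(g)$ and $D_{X'}(g^*)$ are at finite Hausdorff distance in a tree, and so they coincide. Define $f$ by
\[f(g)=g^*,\qquad D_{X'}f=hD_X .\]
By (T2), this map is well defined, is equivariant, multiplies arclength on leaves by $e^t$, and is a bounded distance from $\varphi$.

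\para{The complementary components}
By (T2), the lifted spine of a component $\tY$ is identified with the union of the lines $D_X(g)$ for $g\subset\partial\tY$. Its edges are the nondegenerate intersections of two such lines. So $h$ carries it equivariantly onto the spine of the corresponding component $\tY'$, matching boundary lines and scaling all lengths by $e^t$. By Theorem \ref{thm:spine}, $Y'=Y_t$, and $f(p)=p_t$ on $\partial\tY$.

\para{The Lipschitz bound}
Let $\sigma:\Lambda\to\tX$ be a Lipschitz section. The map $g\mapsto g^*$ is H\"older on $\Lambda$, since it is induced by the boundary map of a quasi-isometry. The map $f\sigma$ is bounded, and \eqref{eq:basic} in $\tX'$ gives
\[d(f\sigma(g_1),f\sigma(g_2))\le2\,d(f\sigma(g_1),g_2^*)+e^t\,d(\sigma(g_1),\sigma(g_2))\]
for all $g_1,g_2\in\Lambda$. Since $f\sigma(g_1)\in g_1^*$, it follows that $f\sigma$ is H\"older. So Lemma \ref{lem:gaps} applies to $f\sigma$.

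Given $p$ and $q$ on distinct leaves, take the section defined by $[p,q]$. Lemma \ref{lem:gaps} and Proposition \ref{prop:boundary} give
\[d(f(p),f(q))\le\sum_{\text{gaps}}d(f\sigma(g),f\sigma(g'))\le e^t\sum_{\text{gaps}}d(\sigma(g),\sigma(g'))\le e^t\,d(p,q).\]

By Theorem \ref{thm:GK}(1), $f$ has an equivariant $e^t$-Lipschitz extension to $\tX$. Conversely, every continuous equivariant map is a bounded distance from $f$ on $\tl$. Considering long segments of a leaf shows that its Lipschitz constant is at least $e^t$. This proves (1).

\para{Lengths of curves}
The lower bound in (2) holds because $D_{X'}$ is $1$-Lipschitz. For the upper bound, let $k$ be a vertical path with endpoints $a,b\in\tl$. Each component of $k\setminus\tl$ consists of two shortest paths from a point $z$ of a spine to $\tl$. The images under $f$ of its two endpoints are at distance at most $2\rho(z_t)$. By Lemma \ref{lem:gaps} and Corollary \ref{cor:rho},
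\[d(f(a),f(b))\le\sum_z2\rho(z_t)\le\sum_z2\rho(z)\le\operatorname{length}(k).\]

Since $D_X(\tl)=T_X$, we can choose $p\in\tl$ with $d_X(p,\gamma p)=i(\gamma,\eta)$. Join $p$ to $\gamma p$ as in (T3), and let $C$ be the total length of the vertical pieces. Then
\[\ell_{X'}(\gamma)\le d(f(p),f(\gamma p))\le e^t\,i(\gamma,\eta)+C.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:inj}
The map $\Ol$ is injective.
\end{corollary}
\begin{proof}
If $\Ol(X)=\Ol(X')$, then $\dTh(X,X')=\dTh(X',X)=0$, so $X=X'$.
\end{proof}

\section{The orthogeodesic foliation map is a homeomorphism}\label{sec:homeo}

\subsection{The image and continuity}
The first lemma is proved as in the measured case \cite[\S5.2]{CF1}.

\begin{lemma}\label{lem:image}
For every $X\in\T(S)$ we have $\Ol(X)\in\MF(\lambda)$.
\end{lemma}
\begin{proof}
Let $\mu\ne0$ be a measured lamination that does not cross $\lambda$. We may assume that its support is minimal, and hence is either contained in $\lambda$ or disjoint from it. In the first case, the leaves of $\mu$ are transverse to the foliation and the transverse measure along them is arclength. Thus $i(\mu,\Ol(X))=\ell_X(\mu)>0$.

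In the second case, $\mu$ is a limit of weighted closed curves in a complementary component $Y$. The group $\pi_1(Y)$ acts properly and cocompactly both on the convex hull of its limit set and on its minimal subtree in the lifted spine. By (T1) and (T2), there is therefore some $\epsilon>0$ with $i(\gamma,\Ol(X))\ge\epsilon\,\ell_X(\gamma)$ for all closed curves $\gamma$ in $Y$. This inequality passes to $\mu$.
\end{proof}

\begin{proposition}\label{prop:cont}
The map $\Ol$ is continuous.
\end{proposition}
\begin{proof}
Let $X_n\to X$, and identify all the universal covers with $\HH^2$ so that the holonomies converge. The induced maps of $\partial\HH^2$ then converge uniformly to the identity. So the realizations $\tl_n$ converge to $\tl$, both leaf by leaf and in the Hausdorff topology on compact sets.

The pseudometrics $d_{X_n}$ are bounded above by $d$, hence equicontinuous. Let $d_\infty$ be the locally uniform limit of a subsequence. We will show that $d_\infty=d_X$ on $\tl$. This suffices, since by (T1) we have, for any point $a$,
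\[i(\gamma,\Ol(X))=\max\{0,\ d_X(a,\gamma^2a)-d_X(a,\gamma a)\},\]
and likewise for $X_n$.

Note that $d_\infty\le d$, with equality on each leaf of $\tl$. We claim that for $p,q\in\tl$,
\begin{equation}\label{eq:zero}
d_\infty(p,q)=0\iff d_X(p,q)=0 .
\end{equation}
We may assume that $p$ and $q$ lie on distinct leaves. Choose $p_n\to p$ and $q_n\to q$ on the corresponding leaves of $\tl_n$.

\para{Points on the boundary of one component}
Suppose that $p,q\in\partial\tY$. If $d_X(p,q)=0$, then both are closest points of $\tl$ to some point $z$. Any $z'$ in the interior of $[p,z]$ has $p$ as its unique closest point, so its closest points on $\tl_n$ converge to $p$. Thus $d_\infty(z',p)=0$, and by continuity $d_\infty(z,p)=0$. The same holds for $q$, so $d_\infty(p,q)=0$.

Conversely, suppose that $d_\infty(p,q)=0$. By (T2), the retractions of $p_n$ and $q_n$ to the spine of $\tY_n$ are joined by a path in the spine whose graph length tends to $0$. Along an edge, the hyperbolic length element is $L^{-1}\cosh^2\!\rho\,dx$, with $L$ as in \eqref{eq:L}. We have $L\ge1$, since $L$ is the hyperbolic cosine of the distance from a boundary geodesic to a bisector disjoint from it. Also, $\rho$ is bounded by the diameter of $X_n$. So the two retractions subconverge to a single point, to which both $p$ and $q$ are closest. Hence $d_X(p,q)=0$.

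\para{Arbitrary points}
Let $\Lambda$ be the set of leaves from $p$ to $q$. If $d_X(p,q)=0$, then (T3) gives a vertical path from $p$ to $q$, and hence a Lipschitz section. Each gap has $d_\infty$-length zero by the previous step. Applying Lemma \ref{lem:gaps} in the metric quotient $T_\infty$ of $(\HH^2,d_\infty)$ gives $d_\infty(p,q)=0$.

If $d_\infty(p,q)=0$, then $p_n$ and $q_n$ are joined by paths whose transverse measures tend to $0$. For $g\in\Lambda$, the $n$th path meets the leaf of $\tl_n$ corresponding to $g$. The intersection points stay bounded by \eqref{eq:basic}, so they accumulate at a point $\sigma(g)\in g$ with $d_\infty(p,\sigma(g))=0$. This defines a section from $p$ to $q$ of $d_\infty$-diameter zero, which is therefore Lipschitz. Each gap has $d_X$-length zero by the previous step, and Lemma \ref{lem:gaps} applied to $D_X\sigma$ gives $d_X(p,q)=0$. This proves \eqref{eq:zero}.

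\medskip
The space $T_\infty$ is connected and satisfies the four-point condition, so it is an $\RR$-tree. By \eqref{eq:zero}, the inclusion of $\tl$ induces an injection $T_X\to T_\infty$. By (T3), every segment of $T_X$ is a finite union of subsegments on which this injection is isometric. Its image is thus an embedded arc of the same length. Embedded arcs in a tree are geodesics, so $d_\infty=d_X$ on $\tl$.
\end{proof}

\subsection{Replacing the complementary subsurfaces}
To prove surjectivity, we start from a surface that has the correct lengths along $\lambda$ and exchange its complementary components for the correct ones. The construction follows the one Thurston used for stretch maps \cite[\S4]{Thu}.

Far out in a spike there are coordinates in which the metric is $dx^2+e^{-2x}dy^2$ and the two sides are level sets of $y$. Call a diffeomorphism of crowned surfaces \emph{admissible} if it is isometric on the boundary and, far out in each spike, has the form $(x,y)\mapsto(x,ky)$ in such coordinates for some constant $k>0$.

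\begin{lemma}\label{lem:replace}
Let $Z\in\T(S)$, and suppose that for each component $W$ of the completion of $Z\setminus\lambda$ we are given an admissible map $\varphi_W:W\to Y_W$. Then the metric on $Z\setminus\lambda$ pulled back by the $\varphi_W$ extends to a hyperbolic structure on $S$ in which the leaves of $\lambda$ are geodesics with unchanged arclength.
\end{lemma}
\begin{proof}
Let $p$ lie on a leaf $g$, and fix a side of $g$. We construct a bi-Lipschitz chart from a half-neighborhood of $p$ on that side into a half-plane of $\HH^2$. It will take leaves of $\lambda$ isometrically to geodesics, and will be a local isometry for the new metric off $\lambda$. If a component $W$ is adjacent to $g$ on this side, then $\varphi_W$ provides such a chart.

Otherwise, leaves of $\lambda$ accumulate on $g$ from this side. A thin box between $g$ and a nearby leaf then meets $Z\setminus\lambda$ only far out in spikes. The horocycles in these spikes extend to a Lipschitz line field on the box that is orthogonal to $\lambda$. Its integral curve through $p$, parametrized by arclength $y$, is $C^{1,1}$ and meets $\lambda$ in a null set. So it has geodesic curvature $\kappa(y)=\pm1$ almost everywhere. In normal coordinates about this curve, the leaves of $\lambda$ are level sets of $y$ and the metric of $Z$ is
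\[dx^2+(\cosh x+\kappa(y)\sinh x)^2\,dy^2 .\]

The new metric is obtained by replacing $dy$ with $k(y)\,dy$, where $k$ is measurable and takes finitely many positive values. The substitution $y'=\int_0^yk$ is bi-Lipschitz and returns the new metric to the displayed form, with curvature function $\kappa(y(y'))$. Solving the Frenet equations gives a $C^{1,1}$ curve in $\HH^2$ with this curvature. Normal coordinates about it are bi-Lipschitz near $p$ and provide the required chart.

The charts for the two sides glue along $g$. Transition maps between the resulting charts, and those defined off $\lambda$, are locally bi-Lipschitz and have isometric derivative almost everywhere. They are therefore local isometries.
\end{proof}

The starting surface comes from the maximal case.

\begin{theorem}[{Thurston \cite[\S9]{Thu}; Th\'eret \cite[Lemma 1.8]{The}}]\label{thm:maximal}
Let $\lambda'$ be a maximal geodesic lamination. If the measured lamination corresponding to $\eta\in\MF(S)$ crosses every minimal sublamination of $\lambda'$, then $\eta$ is the class of the horocyclic foliation of $\lambda'$ on some $Z\in\T(S)$.
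\end{theorem}

\begin{proposition}\label{prop:surj}
Every $\eta\in\MF(\lambda)$ is in the image of $\Ol$.
\end{proposition}
\begin{proof}
Complete $\lambda$ to a maximal lamination $\lambda'$ by adding finitely many leaves. A minimal sublamination of $\lambda'$ carries a measure and does not cross $\lambda$, so $\eta$ crosses it. Let $Z$ be given by Theorem \ref{thm:maximal}. Let $\cF$ be its horocyclic foliation, with the unfoliated center of each triangle collapsed to a tripod.

Consider a component $W$ of the completion of $Z\setminus\lambda$. The foliation $\cF$ is transverse to $\partial W$ and induces arclength on it. Far out in each spike, its leaves are horocyclic arcs.

No leaf of $\cF|_W$, singular or not, contains an embedded loop. Such a loop would be essential, would have zero intersection number with $\eta$, and would not cross $\lambda$, contradicting $\eta\in\MF(\lambda)$. Now a measured foliation on a compact surface decomposes into bands of proper arcs, annuli of closed leaves, and minimal domains \cite{FLP}. Apply this to $W$ with its spikes truncated. The frontier of a minimal domain would contain a loop of saddle connections, so only bands occur. Hence every regular leaf of $\cF|_W$ is a proper arc, and every singular leaf is a finite tree with at least three endpoints, all on $\partial W$.

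The leaf space of $\cF|_W$ is therefore a marked metric ribbon graph $\Gamma_W$ of the type of $W$, with all valences at least $3$. By Theorem \ref{thm:spine}, there is a crowned surface $Y_W$ with spine $\Gamma_W$. Collapse the saddle connections of $\cF|_W$ by Whitehead moves. The result and the orthogeodesic foliation of $Y_W$ are both copies of the foliation of the thickening of $\Gamma_W$ by its fibers. So there is a homeomorphism $W\to Y_W$ matching them, and it is isometric on the boundary.

In both surfaces, two boundary points over the same distant point of a ray lie on a common horocycle. We can thus isotope this homeomorphism rel boundary to an admissible map $\varphi_W$. Far out in the spikes, the isotopy only moves orthogeodesic leaves to horocycles.

Let $X$ be the surface given by Lemma \ref{lem:replace}. Its complementary components are the $Y_W$. By construction, $\Ol(X)$ differs from $\cF$ by finitely many Whitehead moves and by isotopies of these components rel boundary. The tracks of these isotopies shrink to points along the spikes, so they extend by the identity across $\lambda$. Hence $\Ol(X)=\eta$.
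\end{proof}

\begin{proof}[Proof of Theorem \ref{main:homeo}]
By Corollary \ref{cor:inj} and Proposition \ref{prop:cont}, $\Ol$ is a continuous injection into $\MF(S)\setminus\{0\}$. Both spaces are manifolds of the same dimension, so $\Ol$ is a homeomorphism onto its image by invariance of domain. The image is $\MF(\lambda)$ by Lemma \ref{lem:image} and Proposition \ref{prop:surj}.
\end{proof}

\section{Dilation rays and their tension laminations}\label{sec:rays}

\begin{proof}[Proof of Theorem \ref{main:rays}]
Parts (1) and (3) follow from Proposition \ref{prop:glue}. For (2), it suffices to consider the tension lamination $E$ from $X_0$ to $X_t$ with $t>0$. Set $K=e^t$. For $0\le s\le t$, let $f_s:\tl\to\tX_s$ be the map of Proposition \ref{prop:glue}. Let $F$ be an equivariant $K$-Lipschitz extension of $f_t$. By Theorem \ref{thm:GK}(2), $F$ multiplies distances by $K$ on every lifted leaf of $E$.

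\para{Minimal sublaminations of $\lambda$ lie in $E$}
Suppose that some optimal map has Lipschitz constant less than $K$ on an open set meeting a minimal sublamination. By minimality and compactness, every long segment of a leaf of this sublamination spends a definite proportion of its length in the open set. So the lifted map stretches long segments of the leaf by a factor of at most $K-\epsilon$, for some $\epsilon>0$. This is impossible, because the lifted map is a bounded distance from $f_t$.

\para{$E$ does not cross $\lambda$}
Suppose that oriented lifted leaves of $E$ and $\lambda$ cross at an angle $\alpha\in(0,\pi)$. The map $F$ stretches both by $K$ onto geodesics, which meet at some angle $\alpha'$. The points at distance $\tau$ from the crossing along the two leaves are at a distance $\delta$ given by
\[\sinh(\delta/2)=\sinh\tau\,\sin(\alpha/2).\]
Letting $\tau\to0$, the Lipschitz bound gives $\alpha'\le\alpha$. Reversing one orientation gives $\pi-\alpha'\le\pi-\alpha$, so $\alpha'=\alpha$. As $\tau\to\infty$ we have $\delta=2\tau+2\log\sin(\alpha/2)+o(1)$. The distance $\delta'$ between the image points therefore satisfies
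\[\delta'-K\delta\longrightarrow2(1-K)\log\sin(\alpha/2)>0,\]
which contradicts the Lipschitz bound.

\para{$E$ has no leaf disjoint from $\lambda$}
Suppose that $m$ is such a leaf. If an end of $m$ does not accumulate on $\lambda$, replace $m$ with a leaf in the accumulation set of that end. We are then in one of two cases:
\begin{enumerate}
\item[(i)] both ends of $m$ accumulate on $\lambda$, or
\item[(ii)] the closure of $m$ is disjoint from $\lambda$.
\end{enumerate}
Lift $m$ to a complementary component $\tY$. Choose points $a_n,b_n\in m$ exiting its two ends, with closest points $p_n,q_n\in\partial\tY$. The numbers $\epsilon_n=d(a_n,p_n)+d(b_n,q_n)$ are bounded, and in case (i) we can arrange that $\epsilon_n\to0$. Since $F$ is $K$-Lipschitz and stretches $m$ by $K$,
\[d(f_t(p_n),f_t(q_n))\ge K\,d(p_n,q_n)-2K\epsilon_n .\]
Proposition \ref{prop:boundary} and Fatou's lemma now give
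\begin{equation}\label{eq:fatou}
\int_0^te^{-s}\,\liminf_{n\to\infty}\cE\big([f_s(p_n),f_s(q_n)]\big)\,ds\le2\liminf_{n\to\infty}\epsilon_n .
\end{equation}

The map $f_s$ is a bounded distance from a lifted change of marking. So the segments in \eqref{eq:fatou} converge to the geodesic $m_s\subset\tX_s$ corresponding to $m$. Dirichlet energy is lower semicontinuous under locally uniform convergence, so the integrand is at least $e^{-s}\cE(m_s)$.

Within a cell, $u=\sinh\rho$ is a positive solution of $u''=u$ along $m_s$. Hence $\rho$ is not constant on any subsegment, and $\cE(m_s)>0$ for every $s$. This contradicts \eqref{eq:fatou} in case (i).

In case (ii), the closure of the projection of $m_s$ is a compact lamination disjoint from $\lambda$. By compactness, the oscillation of $\rho$ on unit segments of its leaves has a positive lower bound. Thus $\cE(m_s)=\infty$ for every $s$, again contradicting \eqref{eq:fatou}. We conclude that $E\subset\lambda$.
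\end{proof}

\section{Further questions}

\para{Homeomorphisms}
The maps in Theorem \ref{main:crowned}(2) come from an extension theorem and need not be injective. It would be useful to have a canonical boundary-tight homeomorphism $Y\to Y_t$, as Thurston has for the ideal triangle.

\para{Harmonic stretch lines}
Calderon and Farre asked whether dilation rays agree with the geodesics of Pan and Wolf \cite[\S15.3]{CF1}. By Theorem \ref{main:conj} both families consist of Thurston geodesics, but the arguments here do not compare them.

\end{document}
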